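# Categoricity without large models for sentences of $L_{\omega_1,\omega}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shelah proved that a sentence of $L_{\omega_1,\omega}$ categorical in $\aleph_1$ has a model of cardinality $\aleph_2$. We show in ZFC that nothing more follows about the existence of models. For each $n$, some complete sentence is categorical in $\aleph_0,\dots,\aleph_n$ and has no model in $\aleph_{n+2}$. More generally, every sentence with a model in $\aleph_{n+1}$ has models in the same infinite cardinals as some complete sentence categorical in $\aleph_0,\dots,\aleph_n$. For $n\ge1$ these sentences are $\omega$-stable. The method also gives complete sentences that fail to be categorical on any prescribed subset of $\{\aleph_m:1\le m<\omega\}$, and in no other infinite cardinal.

## Annotated Content

§0 Introduction.

> [We describe the existence problem, the earlier work and the results.]

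§1 How much does a cube remember?

> [Continuous towers trivialise cocycles on small sets. A point beyond a closed set trivialises certain cocycles on large sets. Together they yield a bit of information that only large sets can see.]

§2 From cochains to models.

> [We turn equations between cochains, taken up to a change of coordinates, into sentences.]

§3 Building the sentences.

> [One linear equation stops the models at $\aleph_{n+1}$. Quadratic equations stop them wherever a given sentence does. Finally we make categoricity fail and return.]

## 0. Introduction

We study how many cardinalities a sentence of $L_{\omega_1,\omega}$ must reach when it is categorical in the first few alephs. Write $\mathrm{Spec}(\varphi)$ for the class of infinite cardinals in which $\varphi$ has a model. By the Löwenheim–Skolem theorem it is an initial segment.

The **positive** results are due to Shelah ([Sh48], [Sh87], [Sh88]; see the summary in [Sh576, §0]). In ZFC, an $\aleph_1$-categorical sentence has a model in $\aleph_2$. If $2^{\aleph_0}<\dots<2^{\aleph_n}$, categoricity in $\aleph_1,\dots,\aleph_n$ gives a model in $\aleph_{n+1}$. If these hypotheses hold for all $n$, there are arbitrarily large models. Recent work in this direction includes [BLS] and [MVY], and [BL] obtains models of size continuum from geometric hypotheses.

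The **examples** are of two kinds. Those of Hart and Shelah [HaSh], analysed further by Baldwin and Kolesnikov [BaKo], are categorical up to a given $\aleph_n$ and no further, but they have arbitrarily large models. The complete sentences of Knight [Kn], Baumgartner [Bau], Hjorth [Hj], and Baldwin, Koerwien and Laskowski [BKL] have bounded spectra, but they do not provide uncountable categoricity. To our knowledge it has remained open whether an $\aleph_1$-categorical sentence must have arbitrarily large models, or even a model in $\aleph_3$.

**Theorem A.** *For every $n<\omega$ there is a complete $\psi\in L_{\omega_1,\omega}$, categorical in $\aleph_0,\dots,\aleph_n$, with $\mathrm{Spec}(\psi)=\{\aleph_0,\dots,\aleph_{n+1}\}$.*

**Theorem B.** *If $\varphi\in L_{\omega_1,\omega}$ has a model in $\aleph_{n+1}$, then there is a complete $\psi\in L_{\omega_1,\omega}$, categorical in $\aleph_0,\dots,\aleph_n$, with $\mathrm{Spec}(\psi)=\mathrm{Spec}(\varphi)$.*

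In both theorems $\psi$ is $\omega$-stable when $n\ge1$. Together with Shelah's theorem, this settles the problem: the spectra of $\aleph_1$-categorical sentences are exactly the spectra of arbitrary sentences that contain $\aleph_2$.

**Theorem C.** *For every $A\subseteq\omega\setminus\{0\}$ there is a complete $\psi\in L_{\omega_1,\omega}$ with models in all infinite cardinals, such that $\psi$ is categorical in an infinite $\kappa$ iff $\kappa\notin\{\aleph_m:m\in A\}$.*

Our method uses two devices resembling ones in Shelah and Villaveces [ShVi], who assume that there are no maximal models and so do not meet the existence problem. The first is to extend a whole **tower** at once and to pass to continuous chains of such extensions, so that the limit does not depend on the choices made. The second is the use of **closure points**: if each element is described by finitely many indices, then an index beyond a closure point is generic over what came before.

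We apply both to cochains. The first makes cocycles on small sets trivial. The second makes certain cocycles on large sets trivial, because no proper piece of such a set is maximal. Combining them gives a bit that is invisible up to $\aleph_n$ and can be read in larger cardinals. To prove Theorem B we write a model of $\varphi$ in such bits.

The homological material of §1 is classical in substance. Theorem 1.2.3 is a form of Goblot's theorem [Go], and 1.4.4(a) is a form of Mitchell's [Mi]; see [Be] for a modern account of this circle of ideas. We prove the cubical versions we need. Hiding a cochain by replacing groups with torsors is the idea of [HaSh]. What we add is the use of inhomogeneous and quadratic equations to control existence.

## 1. How much does a cube remember?

### 1.1 Cells and systems

**Hypothesis 1.1.1.** All vector spaces are over $\mathbb F_2$. We write $s+a$ for $s\cup\{a\}$ and $s-a$ for $s\setminus\{a\}$.

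**Definition 1.1.2.** Let $I$ be a set.

1. A **$j$-cell** of $I$ is a pair $(s,d)$ of disjoint finite subsets of $I$ with $|d|=j$. Its **base** is $s$ and its **support** is $s\cup d$. Its **faces** are the cells $(s,d-a)$ and $(s+a,d-a)$ for $a\in d$.
2. A **system** $F$ on $I$ is a family of vector spaces $F(s)$, for finite $s\subseteq I$, such that $F(t)$ is a subspace of $F(s)$ whenever $s\subseteq t$.
3. A **$j$-cochain** of $F$ is a function $c$ on the $j$-cells with $c(s,d)\in F(s)$. The cochain $\delta c$ sends a $(j+1)$-cell to the sum of the values of $c$ on its faces. Cochains of negative degree are $0$.
4. We call $c$ a **cocycle** if $\delta c=0$. If $c=\delta b$, then $c$ is a **coboundary** and $b$ is a **primitive** of $c$. As $\delta\delta=0$, we may let $H^j(I,F)$ be the space of $j$-cocycles modulo coboundaries.

Systems and cochains restrict to subsets of $I$. A $0$-cocycle is a constant function.

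Suppose $a\notin J$ and $F$ is a system on $J+a$. A cochain $c$ on $J+a$ amounts to three cochains on $J$:
$$c^-(s,d)=c(s,d),\qquad c^+(s,d)=c(s+a,d),\qquad c^a(s,d)=c(s,d+a).$$
Here $c^-$ and $c^a$ are cochains of $F$, and $c^+$ is a cochain of the subsystem $F^+(s)=F(s+a)$. This is a tower with two storeys $c^-,c^+$, joined by $c^a$, whose degree is one less. Listing faces gives
$$(\delta c)^\pm=\delta(c^\pm),\qquad (\delta c)^a=c^-+c^++\delta(c^a).\tag{$*$}$$

### 1.2 Small sets. Continuous towers

**Fact 1.2.1.** *If $I$ is finite and $j\ge1$, then $H^j(I,F)=0$.*

*Proof.* Use induction on $|I|$, for all systems at once. The empty set has no $j$-cells. Let $c$ be a cocycle on $J+a$. Choose a primitive $b^+$ of $c^+$ in $F^+$, and put $b^a=0$ and $b^-=c^a+b^+$. By $(*)$, $\delta b=c$. $\square_{1.2.1}$

**Claim 1.2.2.** *Let $c$ be a $j$-cocycle on $J+a$. If $H^j(J,F^+)=H^{j-1}(J,F)=0$, then every primitive of $c$ on $J$ extends to a primitive on $J+a$.*

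*Proof.* Let $b^-$ be the given primitive, and choose a primitive $b^+$ of $c^+$ in $F^+$. By $(*)$, $c^a+b^-+b^+$ is a $(j-1)$-cocycle of $F$ on $J$. Let $b^a$ be a primitive of it. Then $\delta b=c$, again by $(*)$. $\square_{1.2.2}$

**Theorem 1.2.3 (Small sets).** *Let $m<\omega$, $j\ge m+2$ and $J\subseteq I$, with $|J|<\aleph_m$ and $|I|\le\aleph_m$. If $c$ is a $j$-cocycle on $I$, then every primitive of $c$ on $J$ extends to a primitive on $I$.*

*Consequently, $H^j(I,F)=0$ whenever $j\ge1$ and $|I|<\aleph_{j-1}$.*

*Proof.* Use induction on $m$, for all systems and all $j\ge m+2$. Enumerate $I\setminus J$ in order type at most $\omega_m$, and add its points to $J$ one at a time. The set $J'$ to which a point is being added has size $<\aleph_m$. Hence all systems on $J'$ have zero cohomology in degrees $j$ and $j-1$. [Why? For $m=0$ use 1.2.1. Otherwise use the induction hypothesis, starting from the empty set.] So 1.2.2 handles successor steps. At limits take unions, since cells have finite support.

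The last sentence follows by taking $J=\emptyset$, or from 1.2.1 if $j=1$. $\square_{1.2.3}$

### 1.3 Large sets. A point to spare

**Definition 1.3.1.** A system $F$ on $I$ is **fading** if there is a decomposition $F(\emptyset)=\bigoplus_tV_t$, indexed by the finite $t\subseteq I$, such that for every $s$
$$F(s)=\bigoplus_{t\supseteq s}\bigl(F(s)\cap V_t\bigr).$$

The restriction of a fading system to $J\subseteq I$ is fading: group the summands according to $t\cap J$.

**Theorem 1.3.2 (Large sets).** *If $F$ is fading and $|I|\ge\aleph_j$, then $H^j(I,F)=0$.*

*Proof.* Use induction on $j$. The value of a $0$-cocycle lies in every $F(s)$, so it is $0$ when $I$ is infinite.

Let $j\ge1$ and let $c$ be a $j$-cocycle. Call $J\subseteq I$ **closed** if $c$ maps the cells of $J$ into $\bigoplus_{t\subseteq J}V_t$. We first show:

$\otimes$ If $J$ is closed and $J\ne I$, then $c$ has a primitive on $J$.

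Choose $a\in I\setminus J$, and let $\pi$ be the projection onto $\bigoplus_{t\subseteq J}V_t$. For $s\subseteq J$, it maps $F(s)$ into itself and kills $F(s+a)$. It also fixes the values of $c^-$. Applying $\pi$ to $c^-+c^++\delta(c^a)=0$ gives $c^-=\delta(\pi c^a)$, as required.

Each value of $c$ has only finitely many nonzero components, and $|I|>\aleph_{j-1}$. So $I$ is the union of an increasing continuous chain of closed sets $J_\alpha$ with $\aleph_{j-1}\le|J_\alpha|<|I|$. We choose increasing primitives $b_\alpha$ of $c$ on $J_\alpha$. Start with $\otimes$, and take unions at limits.

Given $b_\alpha$, use $\otimes$ to get some primitive $b'$ on $J_{\alpha+1}$. On $J_\alpha$ the sum $b_\alpha+b'$ is a $(j-1)$-cocycle. By the induction hypothesis it equals $\delta f$ for some $f$ (with $f=0$ if $j=1$). Extend $f$ by zero to $J_{\alpha+1}$, and let $b_{\alpha+1}=b'+\delta f$. This is a primitive extending $b_\alpha$. The union of the $b_\alpha$ is a primitive on $I$. $\square_{1.3.2}$

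### 1.4 A hidden bit

**Definition 1.4.1.** For systems $F,F'$ let $(F\otimes F')(s)=F(s)\otimes F'(s)$. If $c$ is an $i$-cochain of $F$ and $c'$ is a $j$-cochain of $F'$, their **cup product** is the $(i+j)$-cochain
$$(c\smile c')(s,d)=\sum_{e\subseteq d,\ |e|=i}c(s,e)\otimes c'(s\cup e,\,d\setminus e).$$

We have the usual rule
$$\delta(c\smile c')=\delta c\smile c'+c\smile\delta c'.$$
[Why? Expand at $(s,d)$ as a sum over $a\in d$ and $e\subseteq d-a$ with $|e|=i$. On the right, the term $c(s,e)\otimes c'((s\cup e)+a,(d\setminus e)-a)$ occurs twice. The remaining terms are those on the left.] Thus the product is well defined on cohomology classes.

**Definition 1.4.2.** Let $C_i(s)$ be the vector space whose basis is the set of $i$-cells of $I$ with base containing $s$. For a cell $\sigma$ let $\partial\sigma$ be the sum of its faces. For a $0$-cell let $\partial\sigma=1\in\mathbb F_2$. Put $B_i(s)=\partial C_i(s)$, so that $B_0$ is the constant system $\mathbb F_2$. Define $i$-cochains of $C_i$ and of $B_i$ by
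$$\iota_i(\sigma)=\sigma,\qquad w_i(\sigma)=\partial\sigma.$$

Then $w_i$ is a cocycle and $\delta\iota_i=w_{i+1}$. For each $s$ the sequence
$$0\to B_{i+1}(s)\to C_i(s)\xrightarrow{\ \partial\ }B_i(s)\to0\tag{$**$}$$
is exact. Indeed, for finite $t\supseteq s$, the cells with base containing $s$ and support inside $t$ form a finite cube, whose reduced homology is zero.

**Claim 1.4.3.** *Let $F$ be any system on $I$, and let $j\ge0$ and $r\ge1$. The map*
$$H^j(I,F)\to H^{j+r}(I,B_r\otimes F),\qquad f\mapsto w_r\smile f,$$
*is injective if $|I|\ge\aleph_{j+r-1}$, and bijective if $|I|\ge\aleph_{j+r}$.*

*Proof.* Tensor $(**)$ with $F(s)$. This gives a short exact sequence of cochain complexes, and hence an exact sequence
$$H^{j+i}(C_i\otimes F)\to H^{j+i}(B_i\otimes F)\to H^{j+i+1}(B_{i+1}\otimes F)\to H^{j+i+1}(C_i\otimes F).$$
If $f$ is a cocycle, then $\iota_i\smile f$ lifts $w_i\smile f$, and its coboundary is $w_{i+1}\smile f$. Also $w_0\smile f=f$. So our map is the composite of the middle arrows for $i<r$.

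The system $C_i\otimes F$ is fading: decompose it according to the base of the cell in the first factor. By 1.3.2, the left-hand groups vanish for all $i<r$ when $|I|\ge\aleph_{j+r-1}$. The right-hand groups vanish too when $|I|\ge\aleph_{j+r}$. $\square_{1.4.3}$

**Conclusion 1.4.4.** *Let $r\ge1$.*

*(a) $w_r$ is a coboundary of $B_r$ iff $|I|<\aleph_{r-1}$.*

*(b) $w_r\smile w_r$ is a coboundary of $B_r\otimes B_r$ iff $|I|<\aleph_{2r-1}$.*

*(c) Let $|I|\ge\aleph_r$, and let $E$ be a vector space, viewed as a constant system. Every $r$-cocycle of $B_r\otimes E$ is cohomologous to $w_r\otimes e$ for some $e\in E$.*

*Proof.* The "if" directions in (a) and (b) are 1.2.3. For (c) and the rest of (a), apply 1.4.3 to a constant system with $j=0$. For the rest of (b), apply 1.4.3 with $F=B_r$ and $j=r$, and use (a). $\square_{1.4.4}$

## 2. From cochains to models

### 2.1 What kind of equations can a sentence express?

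**Hypothesis 2.1.1.** From now on $I$ is an infinite set of urelements, and $\mathrm{HF}(I)$ consists of $I$ and the hereditarily finite sets over it. In particular $\omega\subseteq\mathrm{HF}(I)$.

A relation given on every $\mathrm{HF}(I)$ is **uniform** if it is preserved and reflected by the maps induced by injections $I\to I'$. Uniform relations are definable in $L_{\omega_1,\omega}$, by a formula independent of $I$. [Why? Every tuple is obtained by substituting distinct urelements into one of countably many tuples of set terms. Whether the relation holds depends only on these terms.]

**Definition 2.1.2.** A **local problem** gives, for every $I$ and every finite $t\subseteq I\cup\omega$, a set $X_t\subseteq\mathrm{HF}(I)$ and a group $G_t\subseteq\mathrm{HF}(I)$ acting on $X_t$ on the right. For $t'\subseteq t$ it gives restriction maps $X_t\to X_{t'}$ and $G_t\to G_{t'}$. These form inverse systems and respect products and actions. We require:

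1. The sets, products, actions and restrictions are uniform, with the indices as arguments.
2. Every compatible family $\langle g_{t'}\in G_{t'}:t'\subsetneq t\rangle$ comes from an element of $G_t$.
3. $X_t$ is a singleton for $t\subseteq\omega$.

A **solution** on $I$ is an element of $\varprojlim X_t$. A **gauge** on $I$ is an element of $\varprojlim G_t$. The gauges form a group acting on the solutions.

**Construction 2.1.3.** All our local problems arise as follows. There is a set of **labels**, each with a finite **scope** contained in $I\cup\omega$, and only finitely many labels have any given scope. A solution assigns to each label a cochain of a prescribed positive degree and system, subject to some equations. A gauge assigns to each label an arbitrary cochain of another prescribed degree and system. At a given label and cell, the equations, the product and the action refer only to labels whose scope, and cells whose support, lie within the given ones.

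To obtain $X_t$ and $G_t$, keep only the labels with scope inside $t$ and the cells of $t\cap I$. The inverse limits are then the original solutions and gauges.

For clause 2, put $0$ at each pair of a label and a cell not covered by the given family. Clause 3 holds because cells of positive dimension have nonempty support. For clause 1, our coefficients will be finite sets of cells, of labelled cells, or of pairs of cells. By $(**)$, membership in $B_r(s)$ for $r\ge1$ means that all bases contain $s$ and the boundary is zero, which is a uniform condition. For $B_r\otimes B_r$ one imposes it in each factor. The operations $\delta$ and $\smile$ and the cochains $w_r$ are plainly uniform.

### 2.2 The sentence of a local problem

**Definition 2.2.1.** The **sentence of a local problem** describes the following structures.

1. One sort is $(\mathrm{HF}(I),\in,I)$ for some infinite $I$, called the **spine**. It has predicates for "has exactly $k$ elements", $k<\omega$.
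2. The other sort is partitioned, by a map to the first, into nonempty sets $T_t$ for finite $t\subseteq I\cup\omega$.
3. $G_t$ acts freely and transitively on $T_t$, on the right.
4. There are equivariant restriction maps $T_t\to T_{t'}$ forming an inverse system, and equivariant maps $e_t:T_t\to X_t$ commuting with restrictions.

Each family of maps is given by a single relation symbol, with the indices as arguments. By uniformity this is a sentence of $L_{\omega_1,\omega}$ in a countable vocabulary. A model has the cardinality of its spine. The cardinality predicates ensure that a submodel which satisfies the sentence, with spine $J$, has the natural copy of $\mathrm{HF}(J)$ as its first sort.

A **frame** of a model is a compatible family $\tau=\langle\tau_t\in T_t\rangle$. It determines the solution $\langle e_t(\tau_t)\rangle$.

**Claim 2.2.2.**

1. *Every model has a frame. If $M\subseteq N$ are models, every frame of $M$ extends to a frame of $N$.*
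2. *The models with spine $I$, up to isomorphisms fixing $I$ pointwise, correspond bijectively to the solutions on $I$ modulo gauges.*

*Proof.* (1) Choose $\tau_t$ by induction on $|t|$, keeping any values given in $M$. Take any $\rho\in T_t$. For $t'\subsetneq t$ write $\tau_{t'}=(\rho{\restriction}t')g_{t'}$. Since the actions are free, the $g_{t'}$ are compatible. They come from some $g\in G_t$, and we let $\tau_t=\rho g$.

(2) A solution $x$ comes from the model with $T_t=\{t\}\times G_t$ and $e_t(t,g)=x_tg$. If $\tau$ is a frame of a model, with solution $x$, then the frames of that model are exactly the $\tau g$ for gauges $g$, and $\tau g$ has solution $xg$. Finally, if frames $\tau,\tau'$ of two models have the same solution, then $\tau_th\mapsto\tau'_th$ defines an isomorphism over $\mathrm{HF}(I)$. $\square_{2.2.2}$

**Definition 2.2.3.** A local problem is **$n$-forgetful** if the following holds whenever $J\subseteq I$, $|J|<\aleph_n$ and $|I|\le\aleph_n$. If solutions $x,y$ on $I$ agree at all $t\subseteq J\cup\omega$, then $y=xg$ for some gauge $g$ which is the identity at all such $t$.

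As usual, a complete sentence is **$\omega$-stable** if, for each countable fragment and each countable model $M$, only countably many types over $M$ are realised in models of the sentence that extend $M$ elementarily for that fragment.

**Claim 2.2.4.** *Let $\psi$ be the sentence of an $n$-forgetful problem with a solution on a set of size $\aleph_n$. Then $\psi$ is complete and categorical in $\aleph_0,\dots,\aleph_n$. If $n\ge1$, then $\psi$ is $\omega$-stable.*

*Proof.* There are models in these cardinals by 2.2.2 and the Löwenheim–Skolem theorem. Uniqueness follows from 2.2.2, using $J=\emptyset$ and 2.1.2(3). As $\psi$ is $\aleph_0$-categorical and has no finite models, it is complete.

Let $n\ge1$, and let $M$ be a countable model with spine $J$. Let $N_1,N_2\supseteq M$ be countable models with the same number of new spine points. After renaming, they have the same spine. Extend a frame of $M$ to frames of $N_1$ and $N_2$. The resulting solutions agree at all $t\subseteq J\cup\omega$. By forgetfulness we can change the first frame, without changing it in $M$, so that the solutions are equal. The isomorphism in 2.2.2 then fixes $M$.

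So $M$ has only countably many countable extensions up to isomorphism over $M$. Each type in question is realised in one of them, by the Löwenheim–Skolem theorem. $\square_{2.2.4}$

## 3. Building the sentences

### 3.1 Stopping as early as possible

**Construction 3.1.1.** Fix $n$. There is one label, with empty scope. A solution is an $(n+2)$-cochain $u$ of $B_{n+3}$ such that
$$\delta u=w_{n+3}.$$
The gauges are the $(n+1)$-cochains $b$ of $B_{n+3}$, under addition. They act by $u\mapsto u+\delta b$.

*Proof of Theorem A.* By 1.4.4(a), a solution on $I$ exists iff $|I|<\aleph_{n+2}$. By 2.2.2 the sentence has the required spectrum.

The sum of two solutions is an $(n+2)$-cocycle. If they agree on $J$, then $0$ is a primitive of this cocycle on $J$. When $|J|<\aleph_n$ and $|I|\le\aleph_n$, that primitive extends to $I$ by 1.2.3. So the problem is $n$-forgetful, and 2.2.4 applies. $\square_{\mathrm A}$

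### 3.2 Stopping anywhere

**Hypothesis 3.2.1.** Fix $\varphi\in L_{\omega_1,\omega}$ and $n<\omega$. Put $r=n+2$, $B=B_r$ and $w=w_r$. Without changing its spectrum, we assume that $\varphi$ is relational and that negation is applied only to atomic formulas. We number its subformulas by natural numbers.

We first express the existence of a model by forbidding certain pairs of choices. This is the familiar description by Hintikka sets.

**Definition 3.2.2.** An **instance** over $I$ is a subformula of $\varphi$ together with an assignment of elements of $I$ to its free variables. Its scope consists of these elements and the number of the subformula.

The **components** of an instance of a conjunction or disjunction are its conjuncts or disjuncts, with the induced assignments. The components of a quantified instance are obtained by substituting the elements of $I$ for the quantified variable.

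Each instance $v$ has a set $D_v$ of **options**. One option is $(v,\mathrm{no})$. If $v$ is a disjunction or is existential, the other options are the pairs $(v,v')$ with $v'$ a component of $v$. Otherwise the only other option is $(v,\mathrm{yes})$.

A **conflict** is an ordered pair $q=(p,p')$ of options of one of these forms:

1. $p=p'=(\varphi,\mathrm{no})$.
2. $p=(v,\mathrm{yes})$ and $p'=(v',\mathrm{no})$, where $v'$ is a component of $v$.
3. $p=(v,v')$ and $p'=(v',\mathrm{no})$.
4. $p=(v,\mathrm{yes})$ and $p'=(v',\mathrm{yes})$, where $v,v'$ are instances of literals that cannot both be true in a structure with universe $I$. We allow $v=v'$.

The scope of a conflict is the union of the scopes of the instances occurring in it.

**Fact 3.2.3.** *$\varphi$ has a model with universe $I$ iff one can select an option from every $D_v$ so that no conflict has both its entries selected.*

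*Proof.* Given a model, select "no" for false instances. For true ones select "yes" or a true component, as appropriate.

Conversely, given such a selection, declare an atomic relation true iff some instance of a positive literal asserting it receives "yes". By induction on formulas, using conflicts 2–4, every instance which does not receive "no" is true. By conflict 1, $\varphi$ is true. $\square_{3.2.3}$

We now replace "$p$ is selected" by a cocycle $c_p$, and the conjunction of two such statements by a cup product.

**Construction 3.2.4.** The labels are the instances and the conflicts. Let $E_v$ be the vector space with basis $D_v$. A cochain $c_v$ of $B\otimes E_v$ has coordinates $c_p$ for $p\in D_v$. These are cochains of $B$, and at each cell only finitely many are nonzero. Let $E_v^0\subseteq E_v$ consist of the vectors whose coordinates sum to $0$.

A solution $(c,z)$ consists of an $r$-cochain $c_v$ of $B\otimes E_v$ for each instance $v$, and a $(2r-1)$-cochain $z_q$ of $B\otimes B$ for each conflict $q=(p,p')$, such that
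$$\delta c_v=0,\qquad \sum_{p\in D_v}c_p=w,\qquad \delta z_q=c_p\smile c_{p'}.$$

A gauge $(b,g)$ consists of $(r-1)$-cochains $b_v$ of $B\otimes E^0_v$ and $(2r-2)$-cochains $g_q$ of $B\otimes B$. The product and the action are
$$(b,g)(\beta,\gamma)=\bigl(b+\beta,\ \langle g_q+\gamma_q+b_p\smile\beta_{p'}\rangle_q\bigr),$$
$$(c,z)(b,g)=\bigl(c+\delta b,\ \langle z_q+\delta g_q+c_p\smile b_{p'}+b_p\smile c_{p'}+b_p\smile\delta b_{p'}\rangle_q\bigr).$$

These are the standard gauge formulas for unitriangular $3\times3$ matrices, and we check them directly. The product defines a group because $\smile$ is bilinear. The action preserves the first two equations. It preserves the third because the coboundary of the new $z_q$ is $(c_p+\delta b_p)\smile(c_{p'}+\delta b_{p'})$.

Finally, write $c,c'$ for $c_p,c_{p'}$, and similarly for $b$ and $\beta$. Acting by $(b,g)$ and then by $(\beta,\gamma)$ adds to $z_q$ the cochain
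$$\delta g_q+\delta\gamma_q+c\smile(b'+\beta')+(b+\beta)\smile c'+b\smile\delta b'+\beta\smile\delta b'+\beta\smile\delta\beta'+\delta b\smile\beta'.$$
Acting by their product adds the same cochain, since $\delta(b\smile\beta')=\delta b\smile\beta'+b\smile\delta\beta'$. So we have a local problem of the form 2.1.3.

**Claim 3.2.5.** *This problem is $n$-forgetful.*

*Proof.* Let $J\subseteq I$ be as in 2.2.3. Call a label **old** if its scope lies in $J\cup\omega$. Suppose the solutions $(c,z)$ and $(\tilde c,\tilde z)$ agree at old labels on the cells of $J$.

Each $c_v+\tilde c_v$ is an $r$-cocycle of $B\otimes E_v^0$, and it vanishes on $J$ if $v$ is old. By 1.2.3 it has a primitive $b_v$, which we choose to vanish on $J$ if $v$ is old. Then $(c,z)(b,0)=(\tilde c,z^*)$ for some $z^*$.

Now each $z^*_q+\tilde z_q$ is a cocycle of degree $2r-1\ge n+2$. It vanishes on $J$ if $q$ is old, because the instances in an old conflict are old. By 1.2.3 it has a primitive $g_q$, vanishing on $J$ if $q$ is old. The gauge $(b,0)(0,g)$ is as required. $\square_{3.2.5}$

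**Theorem 3.2.6.** *There is a solution on $I$ iff either $|I|\le\aleph_{2n+2}$ or $\varphi$ has a model with universe $I$.*

*Proof.* Given any selection of options, put $c_p=w$ if $p$ is selected and $c_p=0$ otherwise. The first two equations hold, and each $c_p\smile c_{p'}$ is $0$ or $w\smile w$.

If $|I|\le\aleph_{2n+2}=\aleph_{2r-2}$, then $w\smile w$ is a coboundary by 1.4.4(b), so the $z_q$ can be found. If $\varphi$ has a model on $I$, use the selection of 3.2.3 and put $z_q=0$.

Conversely, let $|I|\ge\aleph_{2r-1}$ and let $(c,z)$ be a solution. By 1.4.4(c), each $c_v$ is cohomologous to $w\otimes e_v$ for some $e_v\in E_v$. We have $e_v\neq0$. [Why? Otherwise $c_v$ is a coboundary. Summing its coordinates makes $w$ a coboundary, contrary to 1.4.4(a).]

For each $v$ select an option $p$ occurring in $e_v$. Then $c_p$ is cohomologous to $w$. If both entries of a conflict $q=(p,p')$ were selected, $w\smile w$ would be cohomologous to $c_p\smile c_{p'}=\delta z_q$. This contradicts 1.4.4(b). By 3.2.3, $\varphi$ has a model on $I$. $\square_{3.2.6}$

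*Proof of Theorem B.* Suppose first that $\varphi$ has a model in $\aleph_{2n+2}$. Let $\psi$ be the sentence of 3.2.4. By 3.2.6 and 2.2.2, $\mathrm{Spec}(\psi)=\mathrm{Spec}(\varphi)$. The other properties follow from 3.2.5 and 2.2.4.

Otherwise the largest member of $\mathrm{Spec}(\varphi)$ is $\aleph_{m+1}$ for some finite $m\ge n$. Use Theorem A for $m$. $\square_{\mathrm B}$

**Conclusion 3.2.7.**

1. *The spectra of $\aleph_1$-categorical sentences of $L_{\omega_1,\omega}$ are exactly the spectra of sentences of $L_{\omega_1,\omega}$ that contain $\aleph_2$.*
2. *For each $n\ge1$, the Hanf number for existence of models of complete $\omega$-stable sentences categorical in $\aleph_0,\dots,\aleph_n$ is $\beth_{\omega_1}$.*
3. *Every $\aleph_1$-categorical sentence has a model of size $2^{\aleph_0}$ if and only if $2^{\aleph_0}\le\aleph_2$.*
4. *Every sentence with an infinite model has the same spectrum as a complete sentence.*

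*Proof.* Parts 1 and 3 follow from Theorems A and B and Shelah's ZFC theorem quoted in §0. For part 2, use Theorem B and two results of Morley (see [Ke]). A sentence with a model in $\beth_{\omega_1}$ has arbitrarily large models, and for each $\alpha<\omega_1$ some sentence has a bounded spectrum containing $\beth_\alpha$. Part 4 is Theorem B with $n=0$, except when the spectrum is $\{\aleph_0\}$. In that case use the Scott sentence of $(\omega,<)$. $\square_{3.2.7}$

### 3.3 Losing categoricity, and getting it back

**Claim 3.3.1.** *For $m\ge1$, $H^{m+1}(I,C_{m+1})\ne0$ iff $|I|=\aleph_m$.*

*Proof.* The group vanishes for $|I|<\aleph_m$ by 1.2.3. It vanishes for $|I|>\aleph_m$ by 1.3.2, as $C_{m+1}$ is fading.

Let $|I|=\aleph_m$. By 1.4.4(a), $w_{m+2}=\delta u$ for some cochain $u$ of $B_{m+2}\subseteq C_{m+1}$. Then $\iota_{m+1}+u$ is a cocycle of $C_{m+1}$. Applying $\partial$ to its values gives $w_{m+1}$, which is not a coboundary, by 1.4.4(a). So $\iota_{m+1}+u$ is not a coboundary either. $\square_{3.3.1}$

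*Proof of Theorem C.* Take the members of $A$ as labels, $m$ having scope $\{m\}$. A solution assigns to each $m\in A$ an $(m+1)$-cocycle of $C_{m+1}$. A gauge assigns to it an $m$-cochain, and acts by adding the coboundary. Let $\psi$ be the sentence of this problem.

By 2.2.2, the models with spine $I$, up to isomorphisms fixing $I$ pointwise, correspond to the elements of
$$\prod_{m\in A}H^{m+1}(I,C_{m+1}).$$
By 3.3.1 this group is nonzero exactly when $|I|=\aleph_m$ for some $m\in A$. Every permutation of $I$ fixes its zero element. So the model of a nonzero element is not isomorphic to the model of zero. Thus $\psi$ is categorical exactly where required. It is complete because it is $\aleph_0$-categorical and has no finite models. $\square_{\mathrm C}$

**Comments.** In Theorem C, every model of a nonzero element is maximal. [Why? A proper extension has a new spine point $a$. Extend a frame, and repeat the proof of $\otimes$ in 1.3.2, projecting onto the span of the cells of the old spine.] So the models which break categoricity are exactly of the kind that [ShVi] excludes by hypothesis.

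Our constructions rely on finite supports and start at $\aleph_0$. We have not proved an analogue of Theorem A for $L_{\lambda^+,\omega}$ and the cardinals $\lambda,\dots,\lambda^{+n}$ when $\lambda\ge\aleph_\omega$.
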